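\documentclass[12pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,enumerate}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{definition}[para]{Definition}
\newtheorem{notation}[para]{Notation}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\newtheorem{corollary}[para]{Corollary}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{introcor}{Corollary}
\numberwithin{equation}{para}

\newcommand\HH{{\mathbb H}}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\EE{{\mathbb E}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\trace}{trace}
\newcommand\SO{{\rm SO}}
\newcommand\isomplus{{\rm Isom}_+}

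\title{Short loops force asymptotically sharp upper rank bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For fixed $\lambda>0$, the largest rank of a discrete group generated by isometries of $\HH^n$ that move a given point by at most $\lambda$ is
$$\big(\cosh(\lambda/2)\big)^{n+o(n)}.$$
The upper bound holds on every complete manifold of sectional curvature at least $-1$, and it is attained by free convex cocompact groups. This determines the optimal exponential rate both in Gromov's short basis theorem and in the $n$-dimensional form of the $\log(2k-1)$ Theorem. The examples come from a phase transition. With high probability, $k$ random isometries of displacement $\lambda$ generate a free convex cocompact group if $k$ is exponentially smaller than $\cosh^n(\lambda/2)$, and a non-discrete group if $k$ is exponentially larger.
\end{abstract}

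\maketitle

\section{Introduction}

Consider a complete orientable hyperbolic $n$-manifold $M=\HH^n/\Gamma$. A Margulis number for $M$ is a length below which the loops at any one point generate a very small group. We shall be concerned with what happens at greater lengths.

\begin{definition}
Let $k\ge2$ be an integer. A number $\mu\ge0$ is a {\it $k$-Margulis number} for $M$ if, for every $P\in\HH^n$, the elements $\gamma\in\Gamma$ with $d(P,\gamma P)<\mu$ generate a group of rank less than $k$. We write $\mu_k(n)$ for the largest number that is a $k$-Margulis number for all orientable hyperbolic $n$-manifolds.
\end{definition}

When $M$ is closed, a positive $2$-Margulis number is a Margulis number in the usual sense. In dimension $3$ the basic tool for studying such numbers is the $\log(2k-1)$ Theorem \cite{cs,accs}, \cite[Theorem 4.1]{acs}. It says that if $g_1,\dots,g_k$ freely generate a Kleinian group and $\lambda_i=d(P,g_iP)$, then
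\begin{equation}\label{classical}
\sum_{i=1}^k\frac1{1+e^{\lambda_i}}\le\frac12 .
\end{equation}
Shalen used the case $k=2$ in \cite{shalen} to bound the volume, and the rank of the fundamental group, of a $3$-manifold with a small optimal Margulis number. In \cite{shalen2} he used the general case to bound the Euler characteristic of any group generated by short loops. Versions of (\ref{classical}) involving the critical exponent hold in all dimensions \cite{hou,bm}. Two questions arise from this body of work. How large can a group generated by loops of given length be, if it is not assumed to be free? And how close is an inequality like (\ref{classical}) to being sufficient for the existence of a discrete group? We answer both questions, to exponential order, as the dimension tends to infinity.

The classical answer to the first question is Gromov's short basis argument \cite{gromov}, which needs only that the sectional curvature is at least $-1$. It produces generators whose directions make angles at least $\alpha$ with one another, where $\sin(\alpha/2)=1/(2\cosh(\lambda/2))$ and $\lambda$ bounds the lengths of the loops. Counting spherical caps then bounds the rank by $(2\cosh(\lambda/2))^{n+o(n)}$. Better estimates for spherical codes lower the factor $2$. They cannot remove it, because there are codes with angle $\alpha$ and $(\sin\alpha)^{-n+o(n)}$ points, and $1/\sin\alpha>\cosh(\lambda/2)$. Our first result, proved below as Theorem \ref{rank theorem}, removes it.

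\begin{TheoremA}
Let $X$ be a complete connected Riemannian manifold of dimension $n\ge2$ with sectional curvature at least $-1$, and let $P\in X$. If a discrete group $\Gamma$ of isometries of $X$ is generated by elements moving $P$ by at most $\lambda$, then
$$\rank\Gamma\le Cn^3(1+\lambda)^2\cosh^{n-1}(\lambda/2),$$
where $C$ is an absolute constant.
\end{TheoremA}

The main result of the paper is a converse. The term $1/(1+e^\lambda)$ in (\ref{classical}) is the visual measure of a half-space of $\HH^3$ at distance $\lambda/2$. In $\HH^n$ this measure is $(\cosh(\lambda/2))^{-n+o(n)}$. We show that every bounded list of displacements which satisfies the resulting inequality with an exponential margin is realized by a discrete free group, and in fact by most choices of generators.

Fix $P\in\HH^n$, identify its stabilizer in $\isomplus(\HH^n)$ with $\SO(n)$, and let $T_\lambda$ be the translation of length $\lambda$ along a fixed geodesic through $P$. A {\it random isometry of displacement $\lambda$} is an element $AT_\lambda B^{-1}$, where $A$ and $B$ are independent and Haar distributed in $\SO(n)$. The next statement is Theorem \ref{threshold} below.

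\begin{TheoremB}
Fix $b,\eta>0$. Let $g_1,\dots,g_k$ be independent random isometries of $\HH^n$ of displacements $\lambda_1,\dots,\lambda_k\in(0,b]$, and set
$$\Sigma=\sum_{i=1}^k\frac1{\cosh^n(\lambda_i/2)} .$$
\begin{enumerate}[(1)]
\item If $\Sigma\le e^{-\eta n}$, then the $g_i$ freely generate a discrete, convex cocompact group with probability tending to $1$ as $n\to\infty$, uniformly in $k$ and the $\lambda_i$.
\item If $\Sigma\ge C_bn^6$, where $C_b$ depends only on $b$, then almost surely the $g_i$ generate a non-discrete group.
\end{enumerate}
\end{TheoremB}

The two theorems combine to give the following exact limits, which appear below as Corollaries \ref{rate} and \ref{higher margulis}.

\begin{introcor}
Fix $\lambda>0$. Let $r(n,\lambda)$ be the largest rank of a subgroup of $\pi_1(M,p)$ generated by loops of length at most $\lambda$, as $(M,p)$ ranges over the based complete $n$-manifolds of sectional curvature at least $-1$. Then
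$$\lim_{n\to\infty}r(n,\lambda)^{1/n}=\cosh(\lambda/2).$$
The limit is unchanged if $M$ is required to be hyperbolic and the loops to form a free basis of $\pi_1(M,p)$.
\end{introcor}

\begin{introcor}
For every $a>1$ we have $\mu_{\lceil a^n\rceil}(n)\to2\arccosh a$ as $n\to\infty$.
\end{introcor}

These limits concern fixed lengths and exponentially large ranks. They do not determine the classical Margulis constant of $\HH^n$, for which see \cite{bel}.

The usual ping-pong argument cannot produce the groups of Theorem B near the threshold. Suppose that all the $\lambda_i$ equal $\lambda$, and that the $2k$ half-spaces of points nearer to $g_i^{\pm1}P$ than to $P$ are disjoint. Rankin's bounds for packings of spherical caps \cite{rankin} then give $2k\le n+1$ if $\cosh(\lambda/2)<\sqrt2$, and $k\le(\cosh(\lambda/2)/\sqrt2)^ne^{o(n)}$ otherwise. Ping-pong does govern the earlier work on random Kleinian groups in \cite{fr,mo,moy}, where the dimension and the number of generators are fixed. Theorem B is closer in spirit to Gromov's phase transition for random groups at density $1/2$ \cite{gromov93}.

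Theorem A is proved in Section \ref{rank section}. We sum the heat kernel over the subgroups generated by initial segments of a short basis. Each new generator raises an entropy by a fixed multiple of the overlap of two heat distributions, and the total entropy is bounded by a packing argument.

The first assertion of Theorem B is proved in two steps. If the group is not free and convex cocompact, then some vector in the solid light cone stays bounded under the letters of a bi-infinite reduced word. In Section \ref{short section} we estimate the behavior of vectors under words of bounded length. Letters may repeat, so the successive steps are dependent; the point of Proposition \ref{moment} is that one still gains a factor for each {\it distinct} generator, which is exactly what is needed to sum over all words. The method of revealing the randomness along a word is that of Broder and Shamir \cite{bs}, and the balance of vertex and edge terms was suggested by Bowen's $f$-invariant \cite{bowen}. In Section \ref{long section} we pass to a limit in Hilbert space, and use recurrence to rule out bounded behavior along infinite words.

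Section \ref{final section} assembles the results. Sections \ref{gen prelim} and \ref{geom prelim} collect background material.

\section{General preliminaries}\label{gen prelim}

The rank of a group is the least number of elements that generate it. We always assume that $n\ge2$. The letter $C$ denotes an absolute constant, whose value may change from one occurrence to the next.

The first lemma is a simple case of the linear programming bound for spherical codes.

\begin{lemma}\label{code}
A family of unit vectors in $\RR^n$ whose pairwise inner products are at most $1/(2n)$ has at most $4n$ members.
\end{lemma}

\begin{proof}
Let $(t_{ij})$ be the Gram matrix, of size $m$, and put $\epsilon=1/(2n)$. We have $\sum t_{ij}\ge0$. Since the matrix has trace $m$ and rank at most $n$, we also have $\sum t_{ij}^2\ge m^2/n$. Thus
$$m^2/(2n)\le\sum_{i,j}(t_{ij}+1)(t_{ij}-\epsilon)\le2m,$$
the last inequality holding because the off-diagonal terms are non-positive.
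\end{proof}

The {\it volume} of a finite family of vectors is the square root of its Gram determinant. For any ordering of the family, it is the product of the distances from each vector to the span of its predecessors. The following is a determinantal form of Shearer's inequality.

\begin{lemma}\label{shearer}
Let $y_0,\dots,y_L\in\RR^n$, where $L\ge1$, and let $Y$ be the span of $y_1,\dots,y_{L-1}$. Let $(I_\alpha)$ be a family of subsets of $\{0,\dots,L\}$ which covers $0$ and $L$ exactly once and every other index exactly twice. Let $V$ be the volume of $(y_0,\dots,y_L)$, and $V_\alpha$ that of $(y_t)_{t\in I_\alpha}$. Then
$$V^2\le\dist(y_0,Y)\dist(y_L,Y)\prod_\alpha V_\alpha .$$
\end{lemma}

\begin{proof}
Use the ordering $1,\dots,L-1,0,L$, and let $D_t$ be the distance from $y_t$ to the span of all its predecessors. Then $V=\prod D_t$ and $V_\alpha\ge\prod_{t\in I_\alpha}D_t$. So $V^2\le D_0D_L\prod V_\alpha$. Finally, $D_0=\dist(y_0,Y)$ and $D_L\le\dist(y_L,Y)$.
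\end{proof}

\begin{para}\label{haar}
We need three standard facts about independent Haar distributed elements $R_1,R_2,\dots$ of $\SO(n)$.

(a) Suppose that we successively reveal fewer than $n-1$ vectors of the form $R_i^{\pm1}y$, where $i$, the sign and $y$ are determined by what has been revealed earlier. By the invariance of Haar measure, the matrices remain conditionally independent, each uniformly distributed among the rotations consistent with what is known. In particular, if $R=R_i^{\pm1}$ has been revealed on exactly the subspace $S$, then $Ry$ is the sum of a known vector of $RS$ and of $\dist(y,S)\,\omega$, with $\omega$ uniform in the unit sphere of $(RS)^\perp$.

(b) Let $\omega$ be uniform in the unit sphere of $\RR^m$, and let $Z$ be a subspace of dimension $z$. For $0\le s<m-z$, the Beta integral gives
$$\EE\dist(\omega,Z)^{-s}=\frac{\Gamma(\frac{m-z-s}2)\,\Gamma(\frac m2)}{\Gamma(\frac{m-s}2)\,\Gamma(\frac{m-z}2)} .$$
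Fix $L$ and $0<\theta<1$. If $n-L\le m\le n$, $z\le L$ and $s=\theta n$, this is $(1-\theta)^{-z/2}+o(1)$ as $n\to\infty$.

(c) Let $w$ be a fixed non-trivial reduced word and let $\epsilon>0$. There is a $c>0$ such that for large $n$ the probability that $|\trace w(R_1,R_2,\dots)|>\epsilon n$ is at most $2e^{-cn^2}$. Indeed, the normalized trace tends to $0$ in probability by asymptotic freeness \cite{collins}. (The statement for ${\rm O}(n)$ implies that for $\SO(n)$, by conditioning on the determinants.) The normalized trace is $O(n^{-1/2})$-Lipschitz for the Hilbert--Schmidt metric, so the bound follows from concentration of measure on products of copies of $\SO(n)$ \cite[Chapter 5]{meckes}.
\end{para}

\section{Geometric preliminaries}\label{geom prelim}

\begin{para}\label{heat}
Let $X$ be a complete connected $n$-manifold with Ricci curvature at least $-(n-1)$. Let $p_t$ be the heat kernel of $\frac12\Delta$, so that $p_t(P,\cdot)$ is a probability density. We use two comparison theorems.

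First, Kuwada and Sturm \cite{ks}, building on Kendall's coupling by reflection \cite{kendall}, proved that the total variation distance between $p_t(P,\cdot)$ and $p_t(P',\cdot)$ is at most the corresponding distance for two points of $\HH^n$ at distance $d(P,P')$.

Second, the distance of Brownian motion from its starting point is stochastically dominated by the corresponding distance in $\HH^n$ \cite[Section 3.5]{hsu}. In $\HH^n$ we have $\frac12\Delta r^2=1+(n-1)r\coth r\le n+nr$. So the mean square distance $m(t)$, which is increasing, satisfies $m(t)\le nt+nt\sqrt{m(t)}$. It follows that
\begin{equation}\label{mean distance}
\int_Xd(P,Q)\,p_t(P,Q)\,dQ\le\sqrt{nt}+nt .
\end{equation}

For $r\ge0$ set
$$\Phi(r)=\int_r^\infty\sech^{n-1}s\,ds\bigg/\int_0^\infty\sech^{n-1}s\,ds .$$
Since $\cosh(r+s)\le e^s\cosh r$, the numerator is at least $(\sech^{n-1}r)/(n-1)$. The denominator lies between $1/(n-1)$ and $\pi/2$. Hence
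\begin{equation}\label{phi bounds}
\Phi(r)\ge\frac{\sech^{n-1}r}{2n}\qquad\text{and}\qquad\Phi(r)\ge1-nr .
\end{equation}
\end{para}

\begin{lemma}\label{overlap}
If $d(P,P')\le\lambda$ and $t=\lambda^2$, then
$$\int_X\min\big(p_t(P,Q),p_t(P',Q)\big)\,dQ\ge\tfrac12\Phi(\lambda/2).$$
\end{lemma}

\begin{proof}
By the first comparison theorem we may take $X=\HH^n$. Reflect a Brownian path from $P$ in the bisector of $P$ and $P'$ until it meets the bisector, and let the two paths agree afterwards. This coupling shows that the integral is at least the probability of meeting the bisector by time $t$.

The distance $r$ to the bisector starts at some $r_0\le\lambda/2$, and is a one-dimensional Brownian motion with drift $\frac{n-1}2\tanh r$. It reaches $0$ with probability $\Phi(r_0)$. Conditioned on doing so, it has drift $\frac{n-1}2\tanh r+\Phi'(r)/\Phi(r)$. The convexity of $\log\cosh$ gives $\Phi'/\Phi\le-(n-1)\tanh r$, so this drift is non-positive. The conditional probability of reaching $0$ by time $\lambda^2$ is therefore at least that for a standard Brownian motion started at $\lambda/2$, which exceeds $1/2$.
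\end{proof}

\begin{para}\label{lorentz}
In hyperbolic space we shall use the hyperboloid model. Vectors of $\RR\times\RR^n$ are written $v=(h,y)$, the quadratic form is $|y|^2-h^2$, and $P=(1,0)$. The translation $T_\lambda$ acts on $h$ and on the first coordinate of $y$, and fixes the other $n-1$ coordinates.

We call $v$ {\it causal} if $h>0$ and $h\ge|y|$. The causal vectors form a convex cone which is preserved by isometries. An isometry that moves $P$ by at most $b$ multiplies the coordinate $h$ of a causal vector by a factor between $e^{-b}$ and $e^b$.

Given isometries $g_1,\dots,g_k$, a {\it letter} is one of the $2k$ symbols $g_i^{\pm1}$. A {\it trajectory} along a finite or infinite reduced word $(s_t)$ is a sequence of vectors $v_t=(h_t,y_t)$ with $v_t=s_tv_{t-1}$. We say that step $t$ {\it uses} $g_i$ if $s_t=g_i^{\pm1}$.
\end{para}

The next criterion is an instance of the principle, due to Sacker and Sell \cite{ss}, that the absence of bounded orbits forces uniform exponential growth.

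\begin{lemma}\label{criterion}
Suppose that no bi-infinite reduced word in $g_1,\dots,g_k$ admits a bounded causal trajectory. Then the $g_i$ freely generate a discrete, convex cocompact group.
\end{lemma}

\begin{proof}
There is an $N$ such that every causal trajectory $(v_t)_{|t|\le N}$ has $\max h_t>2h_0$. Otherwise, normalizing by $h_0=1$ and letting $N\to\infty$, we would obtain a bounded bi-infinite causal trajectory by compactness.

Let $b$ bound the displacements of the $g_i$. Consider the trajectory with $v_0=P$ along a reduced word of large length $L$. Then $h_t=\cosh d(P,v_t)\ge1$. From any index in $[N,L-N]$ we can move by at most $N$ so as to double $h$. Start at $\lfloor L/2\rfloor$ and repeat this until we leave $[N,L-N]$. We reach an index $t$ within $N$ of $0$ or $L$ such that $h_t\ge2^{L/(2N)-2}$. For large $L$ it is not within $N$ of $0$, where $h\le e^{bN}$. Hence $h_L\ge e^{-bN}2^{L/(2N)-2}$.

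Thus the orbit map is a quasi-isometric embedding of the free group in $\HH^n$, and the conclusion follows.
\end{proof}

The number $\cosh(\lambda/2)$ enters the proof of Theorem B through the following inequality.

\begin{lemma}\label{boost}
Let $(h,y)$ be causal, let $(h',y')=T_{\pm\lambda}(h,y)$, and let $u\in\RR^{n-1}$ consist of the last $n-1$ coordinates of $y$. Then for every $\tau>0$,
$$\frac{|u|^2+\tau^2}{\sqrt{(|y|^2+\tau^2)(|y'|^2+\tau^2)}}\le\sech^2(\lambda/2)+\frac{\tau^2}{hh'} .$$
\end{lemma}

\begin{proof}
Write $y=(x,u)$ and $y'=(x',u)$, and put $m^2=h^2-x^2=h'^2-x'^2$, so that $m^2\ge|u|^2$. With $x$ and $x'$ fixed, the left side increases with $|u|^2$. Replacing $|u|^2$ by $m^2$ bounds it by $(m^2+\tau^2)/(hh')$. If $m>0$, then $h=m\cosh a$ and $h'=m\cosh a'$ with $|a-a'|=\lambda$. Hence $hh'\ge m^2(1+\cosh\lambda)/2=m^2\cosh^2(\lambda/2)$.
\end{proof}

\section{Short generators and upper rank bounds}\label{rank section}

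\begin{notation}
In this section $X$, $P$ and $\Gamma$ are as in Theorem A, and $|\gamma|=d(P,\gamma P)$. We assume for now that $P$ has trivial stabilizer.

Following \cite{gromov}, set $\Gamma_0=\{1\}$. As long as $\Gamma_{i-1}\ne\Gamma$, choose $\gamma_i\in\Gamma-\Gamma_{i-1}$ with $\ell_i=|\gamma_i|$ minimal, and set $\Gamma_i=\langle\Gamma_{i-1},\gamma_i\rangle$. The $\ell_i$ are positive, non-decreasing and at most $\lambda$, so by discreteness the process terminates. The group $\Gamma_{i-1}$ contains every $\gamma$ with $|\gamma|<\ell_i$. In particular $d(\gamma_iP,\gamma_jP)\ge\ell_j$ when $i<j$.
\end{notation}

\begin{proposition}\label{one range}
For $0<\delta\le\ell$, the number of indices $i$ with $\delta\le\ell_i\le\ell$ is at most
$$C\,\frac{n\log(\ell/\delta)+n^2(1+\ell)^2}{\Phi(\ell/2)} .$$
\end{proposition}

\begin{proof}
We may assume that there is such an index. Write $p=p_{\ell^2}$, and let $\nu$ be the probability measure $p(P,Q)\,dQ$. For a subgroup $H$ of $\Gamma$ set
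$$\Theta_H(Q)=\sum_{\gamma\in H}p(\gamma P,Q).$$
This function is positive and $H$-invariant. Writing $X/H$ for a measurable fundamental domain, we have
\begin{equation}\label{unfold}
\int_X\phi\,d\nu=\int_{X/H}\phi\,\Theta_H
\end{equation}
for every $H$-invariant function $\phi\ge0$. In particular $\Theta_H$ is finite almost everywhere.

Suppose that $\ell_i\le\ell$, and put $f_i=\log(\Theta_{\Gamma_i}/\Theta_{\Gamma_{i-1}})\ge0$. The cosets $\Gamma_{i-1}$ and $\gamma_i\Gamma_{i-1}$ are disjoint, so
$$\Theta_{\Gamma_i}(\gamma_i^{-1}Q)=\Theta_{\Gamma_i}(Q)\ge\Theta_{\Gamma_{i-1}}(Q)+\Theta_{\Gamma_{i-1}}(\gamma_i^{-1}Q).$$
It follows that $f_i(Q)+f_i(\gamma_i^{-1}Q)\ge\log4$. Integrate this against $\min(p(P,Q),p(\gamma_iP,Q))$. Each of the two terms on the left contributes at most $\int f_i\,d\nu$, so Lemma \ref{overlap} gives
\begin{equation}\label{increment}
\int f_i\,d\nu\ge\frac{\log2}2\,\Phi(\ell/2).
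\end{equation}

Let $i_0$ be the first index with $\ell_{i_0}\ge\delta$, and let $H=\Gamma_{i_0-1}$. The sum of the $f_i$ over the indices being counted is at most $\log(\Theta_\Gamma/\Theta_H)$. We now bound the integral of this function.

Since $H$ contains every $\gamma$ with $|\gamma|<\delta$, the sets $\gamma HP$ belonging to distinct cosets are at distance at least $\delta$. Let $N(R)$ be the number of these sets that come within $R$ of a given point $Q$, and choose in each of them a point within $R$ of $Q$. The balls of radius $\delta/2$ about the chosen points are disjoint and have equal volumes. They lie in the ball of radius $2R+\delta/2$ about any one of the points. The Bishop--Gromov inequality therefore gives
$$N(R)\le(1+4R/\delta)^ne^{2nR}\le(4\ell/\delta)^ne^{sR/2},\qquad\text{where }s=2n(2+1/\ell).$$
Consequently
$$Z(Q):=\sum_{\gamma H}e^{-s\,d(Q,\gamma HP)}=\int_0^\infty se^{-sR}N(R)\,dR\le2(4\ell/\delta)^n .$$
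Put $\rho(Q)=d(Q,HP)\le d(Q,P)$. By (\ref{unfold}),
$$\int\frac{\Theta_\Gamma}{\Theta_H}\,e^{-s\rho}\,d\nu=\int_{X/H}\Theta_\Gamma\,e^{-s\rho}=\int_{X/\Gamma}\Theta_\Gamma Z\le2(4\ell/\delta)^n .$$
Jensen's inequality and (\ref{mean distance}) now yield
$$\int\log\frac{\Theta_\Gamma}{\Theta_H}\,d\nu\le\log\big(2(4\ell/\delta)^n\big)+s(\sqrt n\,\ell+n\ell^2)\le n\log(\ell/\delta)+Cn^2(1+\ell)^2 .$$
Comparing this with (\ref{increment}) completes the proof.
\end{proof}

\begin{theorem}\label{rank theorem}
Let $X$ be a complete connected $n$-manifold of sectional curvature at least $-1$. If a discrete group $\Gamma$ of isometries of $X$ is generated by elements moving a point $P$ by at most $\lambda$, then
$$\rank\Gamma\le Cn^3(1+\lambda)^2\cosh^{n-1}(\lambda/2).$$
\end{theorem}

\begin{proof}
The given generators are finite in number, points with trivial stabilizer are dense, and the bound is continuous in $\lambda$. So we may assume that $P$ has trivial stabilizer. We count the elements $\gamma_i$.

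If $\lambda\ge1/n$, apply Proposition \ref{one range} with $\delta=1/n$ and $\ell=\lambda$. By (\ref{phi bounds}), the number of $i$ with $\ell_i\ge1/n$ satisfies a bound of the required form.

Suppose that some $\ell_i$ is less than $1/n$. Let $m_1$ be the largest such length. Having defined $m_a$, let $m_{a+1}$ be the largest $\ell_i$ less than $m_a/(2n)$, if there is one. Every $\ell_i<1/n$ lies in one of the intervals $[m_a/(2n),m_a]$. Since $\Phi(m_a/2)\ge1/2$, Proposition \ref{one range} shows that each interval accounts for at most $Cn^2$ indices. It remains to show that there are at most $4n$ intervals.

Suppose that $i<j$ and $\ell_j\le1$, and let $\alpha$ be the angle between minimizing geodesics from $P$ to $\gamma_iP$ and to $\gamma_jP$. Toponogov's theorem gives
$$\cosh\ell_j\le\cosh\ell_i\cosh\ell_j-\sinh\ell_i\sinh\ell_j\cos\alpha .$$
Thus $\cos\alpha\le\tanh(\ell_i/2)/\tanh\ell_j\le\ell_i/\ell_j$. Choose one $\gamma_i$ of each length $m_a$, together with a minimizing geodesic. The initial directions have pairwise inner products at most $1/(2n)$, so by Lemma \ref{code} there are at most $4n$ of them.
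\end{proof}

\section{Random isometries and short words}\label{short section}

\begin{notation}\label{gates}
In this section and the next we fix $b,\eta>0$. We consider displacements $\lambda_1,\dots,\lambda_k\in(0,b]$ satisfying
\begin{equation}\label{margin}
\sum_{i=1}^ke^{-n\kappa_i}\le e^{-\eta n},\qquad\text{where }\kappa_i=\log\cosh(\lambda_i/2).
\end{equation}
This forces $k\le\cosh^n(b/2)$. We write $g_i=A_iT_{\lambda_i}B_i^{-1}$, and call the $2k$ independent rotations $A_i,B_i$ the {\it gates}. The letter $g_i$ has {\it entrance} $B_i$ and {\it exit} $A_i$. The letter $g_i^{-1}=B_iT_{-\lambda_i}A_i^{-1}$ has entrance $A_i$ and exit $B_i$. A word is reduced exactly when the exit of each letter is a different gate from the entrance of the next.

Let $W=(s_1,\dots,s_L)$ be a reduced word with $L\ge1$, and let $\alpha_t$ and $\beta_t$ be the entrance and exit of $s_t$. Let $J(W)$ be the set of $i$ such that $g_i$ is used in $W$, and put
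$$j(W)=\#J(W),\qquad\kappa(W)=\sum_{i\in J(W)}\kappa_i .$$
Thus a generator is counted once, however often it is used.

Let $(v_t)_{0\le t\le L}$ be any trajectory along $W$, causal or not. The vectors $\alpha_t^{-1}y_{t-1}$ and $\beta_t^{-1}y_t$ have the same last $n-1$ coordinates, which form a vector $u_t\in\RR^{n-1}$. For $i\in J(W)$ let
$$\sigma_i=\min\bigg\{\frac{|u_t|^2}{|y_{t-1}|\,|y_t|}:\text{ step }t\text{ uses }g_i\bigg\}.$$
Let $Y$ be the span of $y_1,\dots,y_{L-1}$, and define
$$F_W(v_0)=\bigg(\dist(y_0,Y)\,\dist(y_L,Y)\prod_{i\in J(W)}\sigma_i\bigg)^{-1/2}.$$
We set $F_W(v_0)=\infty$ if some $y_t$, or one of these factors, vanishes.
\end{notation}

\begin{proposition}\label{moment}
Given $L$ and $0<\theta<1$, there is a constant $K$ such that for all sufficiently large $n$,
$$\EE\,F_W(v_0)^{\theta n}\le K|y_0|^{-\theta n}$$
for every reduced word $W$ of length $L$ and every $v_0=(h_0,y_0)$ with $y_0\ne0$.
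\end{proposition}

\begin{proof}
For a gate $\alpha$, let $I_\alpha$ consist of the indices $t-1$ with $\alpha_t=\alpha$ and the indices $t$ with $\beta_t=\alpha$. Because $W$ is reduced, no index enters $I_\alpha$ in both ways, and the sets $I_\alpha$ satisfy the hypothesis of Lemma \ref{shearer}. Define $V$ and $V_\alpha$ as in that lemma. Each step using $g_i$ contributes one index to $I_{A_i}$ and one to $I_{B_i}$. Let $U_i$ be the volume of the family of the $u_t$ belonging to these steps.

We reveal the trajectory one step at a time. At step $t$, which uses $g_i$ say, we first reveal $\alpha_t^{-1}y_{t-1}$. This determines $\beta_t^{-1}y_t$ and $h_t$, and we then reveal $y_t$. Define four distances:
\begin{itemize}
\item $a_t$, from $y_{t-1}$ to the span of the $y_r$ whose indices were contributed to $I_{\alpha_t}$ by earlier steps;
\item $b_t$, from $y_t$ to the span of the $y_r$ whose indices were contributed to $I_{\beta_t}$ by earlier steps;
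\item $c_t$, from $u_t$ to the span of the $u_r$ belonging to earlier steps that use $g_i$;
\item $D_t$, from $y_t$ to the span of $y_0,\dots,y_{t-1}$.
\end{itemize}
Let $S$ be the image under $\alpha_t^{-1}$ of the first of these spans, and let $e_1$ be the first basis vector of $\RR^n$. Then $c_t$ is the distance from $\alpha_t^{-1}y_{t-1}$ to $S+\RR e_1$. By \ref{haar}(a), conditionally on the past we have $c_t=a_t\dist(\omega,Z)$, where $\omega$ is uniform in the unit sphere of $S^\perp$ and $Z\subset S^\perp$ is a known subspace of dimension at most $1$. In the same way, conditionally on everything revealed before $y_t$, we have $D_t=b_t\dist(\omega',Z')$. Here $\omega'$ is uniform in the unit sphere of a known subspace of codimension at most $L$, and $Z'$ is a known subspace of it of dimension at most $L$.

We have $a_1=|y_0|$, $a_t\ge D_{t-1}$ for $t>1$, and $b_t\ge c_t$. So by induction all these distances are almost surely positive. Set
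$$G=\prod_{t=1}^L\frac{a_t}{c_t}\cdot\frac{b_t}{D_t}=\frac{|y_0|\prod_\alpha V_\alpha}{V\prod_{i\in J(W)}U_i},$$
where the second expression comes from writing each volume as a product of distances. Applying \ref{haar}(b) conditionally $2L$ times, we get $\EE\,G^{\theta n}\le K$. It therefore suffices to show that $F_W(v_0)\le G/|y_0|$.

Let step $t$ use $g_i$. Let $\alpha$ be $A_i$ or $B_i$, and let $r\in\{t-1,t\}$ be the index that this step contributes to $I_\alpha$. Consider the family formed by $e_1$ and the vectors $\alpha^{-1}y_q$ for $q\in I_\alpha$. Computing its volume with $e_1$ first gives $U_i$. Computing it with $e_1$ last gives $V_\alpha$ times the distance from $e_1$ to the span of the other vectors. Hence
$$U_i\le V_\alpha\dist(e_1,\RR\alpha^{-1}y_r)=V_\alpha\,|u_t|/|y_r| .$$
Multiplying the inequalities for the two gates and minimizing over $t$, we obtain $U_i^2\le V_{A_i}V_{B_i}\sigma_i$. Together with Lemma \ref{shearer} this gives
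$$\frac{G^2}{|y_0|^2}\ge\frac{\prod_\alpha V_\alpha}{V^2\prod_i\sigma_i}\ge F_W(v_0)^2 .\qedhere$$
\end{proof}

\begin{definition}\label{regular}
Let $\mathcal B$ be the product of $[0,1]$ with the unit ball of $\RR^n$, equipped with Lebesgue measure normalized to have total mass $1$. Let $m\ge2$ be an integer and put $\theta=1-1/m$. A choice of gates is {\it $m$-regular} if the following two conditions hold.
\begin{enumerate}[(1)]
\item Every non-empty reduced word $W$ of length at most $m$ satisfies
$$\int_{\mathcal B}F_W(v)^{\theta n}\,dv\le\exp\big(n(\kappa(W)-\eta j(W)/2)\big).$$
\item Every non-trivial reduced word of length at most $2m$ in the gates has trace of absolute value at most $n/m$.
\end{enumerate}
\end{definition}

\begin{corollary}\label{likely}
For fixed $m$, the gates are $m$-regular with probability tending to $1$ as $n\to\infty$, uniformly over the displacements satisfying (\ref{margin}).
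\end{corollary}

\begin{proof}
We have $\int_{\mathcal B}|y|^{-\theta n}\,dv=1/(1-\theta)$. By Proposition \ref{moment} and Markov's inequality, a given $W$ violates (1) with probability at most $K'e^{-n\kappa(W)+\eta nj(W)/2}$, where $K'$ depends only on $m$. The number of words of length at most $m$ with a given set $J(W)$ is bounded in terms of $m$. By (\ref{margin}),
$$\sum_{\#J=j}\ \prod_{i\in J}e^{-n\kappa_i}\le e^{-\eta nj}.$$
So (1) fails with probability $O(e^{-\eta n/2})$. Condition (2) involves $e^{O(n)}$ words, of boundedly many types up to renaming the gates. It therefore holds with probability tending to $1$ by \ref{haar}(c).
\end{proof}

\section{From short words to convex cocompactness}\label{long section}

\begin{notation}
By a {\it regular sequence} we mean a sequence, indexed by $\nu=2,3,\dots$, whose $\nu$th term consists of a dimension $n\ge\nu$, displacements in $(0,b]$ satisfying (\ref{margin}), and a choice of gates which is $m$-regular for $2\le m\le\nu$. The gates are now fixed matrices. We usually suppress the index $\nu$.

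Fix $c\in(0,1)$ such that
\begin{equation}\label{choice of c}
1+c^2\cosh^2(b/2)\le e^{\eta/2}.
\end{equation}
Given vectors $y_0,\dots,y_L$ in a Hilbert space, real numbers $x_1,\dots,x_{L-1}$, and $\tau>0$, we write
$$N_r=\bigg(\Big|y_r-\sum_{0<t<L}x_ty_t\Big|^2+\tau^2\Big(1+\sum_{0<t<L}x_t^2\Big)\bigg)^{1/2}\qquad\text{for }r=0,L .$$
\end{notation}

Regularity controls an average over trajectories. The next lemma turns this into information about every causal trajectory.

\begin{lemma}\label{every}
Fix a regular sequence, integers $L,j\ge1$, real numbers $x_1,\dots,x_{L-1}$, and $\delta\in(0,1)$. Put $\tau=c\delta$. For each large $\nu$, let $(v_t)$ be a causal trajectory with all $h_t\le1$, along a reduced word $W$ of length $L$ with $j(W)=j$. Suppose that every generator used in $W$ is used in some step $t$ with $h_{t-1},h_t\ge\delta$. Then
$$\liminf_{\nu\to\infty}N_0N_L\ge\tau^2e^{\eta j/2}.$$
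\end{lemma}

\begin{proof}
The conclusion is unchanged if the $v_t$, $\delta$ and $\tau$ are all divided by $3$, so we may assume that $h_t\le1/3$ and $\tau\le1/3$. Let $(\tilde v_t)$ be the trajectory along $W$ with
$$\tilde v_0=v_0+(\xi,\tau z),$$
where $\xi$ is uniform in $[0,1/n]$ and $z$ is independent of $\xi$ and uniform in the unit ball of $\RR^n$. Thus $\tilde v_0$ is uniform in a subset of $\mathcal B$ of measure $\tau^n/n$. In the next two paragraphs, $o(1)$ denotes a quantity tending to $0$ in probability with respect to $(\xi,z)$ as $\nu\to\infty$.

Put $z_0=z$ and $z_t=\beta_t\alpha_t^{-1}z_{t-1}$. Each $z_t$ is uniform in the ball, so its inner product with a given vector of bounded length is $o(1)$. In particular the first coordinate of $\alpha_t^{-1}z_{t-1}$ is $o(1)$, and by induction
$$\tilde v_t=v_t+(0,\tau z_t)+o(1).$$
For an orthogonal matrix $R$ we have $\langle z,Rz\rangle=(\trace R)/n+o(1)$, uniformly in $R$. If $t<t'$, then $z_{t'}$ is the image of $z_t$ under a non-trivial reduced word in the gates. So \ref{regular}(2) gives $\langle z_t,z_{t'}\rangle=o(1)$. Thus, up to errors $o(1)$, the $z_t$ are orthonormal, and orthogonal to all of $y_0,\dots,y_L$.

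Let $\tilde Y$, $\tilde u_t$ and $\tilde\sigma_i$ be defined for $(\tilde v_t)$ as in \ref{gates}. We obtain $\dist(\tilde y_r,\tilde Y)\le N_r+o(1)$ for $r=0,L$, as well as
$$|\tilde y_t|^2=|y_t|^2+\tau^2+o(1),\qquad|\tilde u_t|^2=|u_t|^2+\tau^2+o(1).$$
Apply Lemma \ref{boost} at a step that uses $g_i$ and has $h_{t-1},h_t\ge\delta$. In view of (\ref{choice of c}) we get
$$\tilde\sigma_i\le e^{-2\kappa_i}+c^2+o(1)\le e^{-2\kappa_i+\eta/2}+o(1).$$

Set $E=(N_0N_L)^{-1/2}e^{\kappa(W)-\eta j/4}$, which is bounded away from $0$ and $\infty$. We have shown that for each $\epsilon>0$ and all large $\nu$, the inequality $F_W\ge(1-\epsilon)E$ holds on a subset of $\mathcal B$ of measure at least $\tau^n/(2n)$. Insert this in \ref{regular}(1) and take $n$th roots. We find that
$$\limsup_{\nu\to\infty}\ \tau E^\theta e^{-\kappa(W)+\eta j/2}\le1$$
for $\theta=1-1/m$ and every $m>L$. Letting $m\to\infty$ gives $\limsup\tau(N_0N_L)^{-1/2}e^{\eta j/4}\le1$, as required.
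\end{proof}

\begin{proposition}\label{no bounded}
There is an integer $m_0$, depending only on $b$ and $\eta$, with the following property. If $n\ge m_0$, the displacements satisfy (\ref{margin}), and the gates are $m$-regular for $2\le m\le m_0$, then no bi-infinite reduced word admits a bounded causal trajectory.
\end{proposition}

\begin{proof}
If not, there is a regular sequence each of whose terms has a bounded causal trajectory $(v_t)_{t\in\ZZ}$ along a reduced word $(s_t)_{t\in\ZZ}$. After scaling and shifting we may assume that $h_0\ge1/2$ and that $h_t\le1$ for all $t$.

Pass to a subsequence along which all the numbers $h_t$ and $\langle y_t,y_{t'}\rangle$ converge, and along which each of the equalities of letters $s_t=s_{t'}$ and $s_t=s_{t'}^{-1}$ is either eventually true or eventually false. In the limit we obtain a reduced word $(s_t)$ in at most countably many generators, numbers $h_t$, and vectors $y_t$ in a separable Hilbert space $\mathcal H$. From now on this notation refers to the limit. We have
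$$0<h_t\le1,\qquad|y_t|\le h_t,\qquad e^{-b}\le h_t/h_{t-1}\le e^b .$$

A {\it segment carrying} a word $W$ of length $L$ is a sequence $(h_{p+t},y_{p+t})_{0\le t\le L}$ such that $(s_{p+1},\dots,s_{p+L})=W$. Call an element of $(\RR\times\mathcal H)^{L+1}$ {\it admissible for $W$} if it lies in the norm closure of the convex hull of these segments. Given a convex combination of finitely many such segments, the corresponding combination in the $\nu$th term is, for large $\nu$, a causal trajectory along a single reduced word. By continuity and Lemma \ref{every}, every sequence $(h'_t,y'_t)_{0\le t\le L}$ that is admissible for $W$ has the following properties.
\begin{enumerate}[(i)]
\item The number $|y'_t|^2-h_t'^2$ does not depend on $t$.
\item Suppose that every generator of $W$ is used in a step with $h'_{t-1},h'_t>\delta$, and put $\tau=c\delta$. Then $N_0N_L\ge\tau^2e^{\eta j(W)/2}$ for every choice of the coefficients $x_t$.
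\end{enumerate}
Let $j(p,q)$ be the number of generators used in steps $p+1,\dots,q$. If the segment from $p$ to $q$ satisfies the hypothesis of (ii), then taking all $x_t=0$ gives
\begin{equation}\label{ends}
e^{\eta j(p,q)/2}\le1+\frac{\max(h_p,h_q)^2}{c^2\delta^2}.
\end{equation}
We now distinguish two cases.

First suppose that $\inf_{t\ge0}h_t=\inf_{t\le0}h_t=0$. For small $\delta$, let $[p,q]$ be the largest interval containing $0$ on which $h_t>\delta$. It is finite, and $h_p,h_q\le e^b\delta$. By (\ref{ends}), $j(p,q)$ is bounded independently of $\delta$. These intervals exhaust $\ZZ$ as $\delta\to0$, so the whole word uses only finitely many generators.

We may therefore fix an interval $[p_0,q_0]$ in which all the generators are used, and a $\delta>0$ with $h_t>\delta$ on $[p_0,q_0]$. With this $\delta$, the inequality (\ref{ends}) holds whenever $p\le p_0$ and $q\ge q_0$. Its left side is at least $e^{\eta/2}$, while its right side can be made arbitrarily close to $1$. This is a contradiction.

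In the remaining case we may assume, after reversing time and inverting the letters if necessary, that $\inf_{t\ge0}h_t>\delta$ for some $\delta>0$. By (\ref{ends}), $j(0,q)$ is bounded. So the letters $s_t$ with $t\ge0$ belong to a finite set $\mathcal S$. Let $\mathcal K$ be the product of $\mathcal S$, the interval $[0,1]$, and the closed unit ball of $\mathcal H$ with its weak topology. This is a compact metrizable space. By Birkhoff's recurrence theorem, the closure of the orbit of $(s_t,h_t,y_t)_{t\ge0}$ under the shift of $\mathcal K^{\mathbb N}$ contains a recurrent point $(s'_t,h'_t,y'_t)_{t\ge0}$. All the $h'_t$ exceed $\delta$.

Each finite piece of this sequence is a weak limit of segments that carry the same word as the piece. A norm-closed convex set is weakly closed, so each such piece is admissible. By recurrence there are times $t\to\infty$ along which $h'_t\to h'_0$, and $y'_t\to y'_0$ weakly. By (i) we also have $|y'_t|\to|y'_0|$ along these times, so that $y'_t\to y'_0$ in norm.

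Given $\epsilon>0$ and a positive integer $r$, we can thus choose times $t_0<\dots<t_{r+1}$ at which the vectors $y'_t$ are within $\epsilon$ of one another. Apply (ii) to the piece from $t_0$ to $t_{r+1}$, with coefficient $1/r$ at each of $t_1,\dots,t_r$ and coefficient $0$ elsewhere. We obtain
$$\tau^2e^{\eta/2}\le\epsilon^2+\tau^2(1+1/r).$$
Since $\tau=c\delta$ is fixed, this is false when $\epsilon$ is small and $r$ is large.
\end{proof}

\section{A sharp threshold for discreteness, and its consequences}\label{final section}

\begin{theorem}\label{threshold}
Fix $b,\eta>0$. Let $g_1,\dots,g_k$ be independent random isometries of $\HH^n$ of displacements $\lambda_i\in(0,b]$, and let $\Sigma=\sum_i\sech^n(\lambda_i/2)$.
\begin{enumerate}[(1)]
\item If $\Sigma\le e^{-\eta n}$, then the $g_i$ freely generate a discrete, convex cocompact group with probability tending to $1$ as $n\to\infty$, uniformly in $k$ and the $\lambda_i$.
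\item If $\Sigma\ge C_bn^6$, where $C_b$ depends only on $b$, then almost surely the $g_i$ generate a non-discrete group.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $m_0$ be given by Proposition \ref{no bounded}. Under the hypothesis of (1), Corollary \ref{likely} shows that with probability tending to $1$ the gates are $m$-regular for $2\le m\le m_0$. Assertion (1) then follows from Proposition \ref{no bounded} and Lemma \ref{criterion}.

For (2), regard the $g_i$ as matrices of size $n+1$. The first spatial coordinates of the vectors $g_iP$ are entries of these matrices. They are independent random variables without atoms, so almost surely they are algebraically independent over $\QQ$. Assume that this holds and that the $g_i$ generate a discrete group.

For $\lambda>0$, let $k(\lambda)$ be the number of $i$ with $\lambda_i\le\lambda$, and let $r$ be the rank of the group generated by the corresponding $g_i$. All matrix entries of that group lie in a field generated by $r(n+1)^2$ numbers. Hence $k(\lambda)\le r(n+1)^2$, and Theorem \ref{rank theorem} gives
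$$k(\lambda)\le Cn^5(1+\lambda)^2\cosh^n(\lambda/2).$$
Divide $(0,b]$ into $\lceil bn\rceil$ intervals of length at most $1/n$. On each of them $\cosh^n(\lambda/2)$ varies by a factor of at most $e^{1/2}$. So each interval contributes at most $Cn^5(1+b)^2$ to $\Sigma$. Thus $\Sigma<C_bn^6$ for a suitable $C_b$.
\end{proof}

\begin{corollary}\label{rate}
For fixed $\lambda>0$ we have $r(n,\lambda)^{1/n}\to\cosh(\lambda/2)$ as $n\to\infty$. The same is true if, in the definition of $r(n,\lambda)$, the manifold $M$ is required to be hyperbolic and the loops to form a free basis of $\pi_1(M,p)$.
\end{corollary}

\begin{proof}
Theorem \ref{rank theorem}, applied to the universal cover of $M$, shows that the upper limit is at most $\cosh(\lambda/2)$. Let $1<a<\cosh(\lambda/2)$, and take $k=\lceil a^n\rceil$ and all $\lambda_i=\lambda$. For some $\eta>0$ and all large $n$ we have $\Sigma\le e^{-\eta n}$. Theorem \ref{threshold} then provides a discrete free group $\Gamma$ of rank $k$ with a basis whose elements move $P$ by $\lambda$. In the orientable manifold $\HH^n/\Gamma$, this basis is represented by loops of length $\lambda$ at the image of $P$. So the lower limit is at least $a$.
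\end{proof}

\begin{corollary}\label{higher margulis}
For every $a>1$ we have $\mu_{\lceil a^n\rceil}(n)\to2\arccosh a$ as $n\to\infty$.
\end{corollary}

\begin{proof}
Put $k=\lceil a^n\rceil$. If $\cosh(\lambda/2)<a$, then the bound in Theorem \ref{rank theorem} is less than $k$ for large $n$, so that $\mu_k(n)\ge\lambda$. If $\cosh(\lambda/2)>a$, then the manifolds constructed in the preceding proof show that $\mu_k(n)\le\lambda$ for large $n$.
\end{proof}

\end{document}
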